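# The vector Riesz transform has larger norm than the Hilbert transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each Riesz transform on $\mathbb R^n$ has the same $L^p$ norm as the Hilbert transform, $H_p=\cot(\pi/2p^*)$. It has been an open question whether the full vector of Riesz transforms has this norm too. We prove that it does not, for every $n\ge2$ and every $p\ne2$. Its weak type $(1,1)$ norm likewise exceeds Davis's constant. For $p>2$ we then determine the norm up to a factor $1.055$ and up to an additive error $O(1/p)$, uniformly in $n$. That upper bound holds on all complete manifolds of nonnegative Bakry–Émery curvature. For $1<p<2$ we prove the upper bound $1/(p-1)$ on all complete manifolds.

## 1. Introduction

Let $\Lambda=(-\Delta)^{1/2}$ and $\mathbf R=\nabla\Lambda^{-1}$. For $1<p<\infty$, let $C_{p,n}$ be the best constant in Stein's inequality
$$\big\|\,|\mathbf Rf|\,\big\|_{L^p(\mathbb R^n)}\le C_{p,n}\|f\|_{L^p(\mathbb R^n)},\qquad f\text{ real valued}.$$
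Put $p'=p/(p-1)$, $p^*=\max(p,p')$ and $H_p=\cot(\pi/2p^*)$.

Stein [St] proved that $\sup_nC_{p,n}<\infty$. The value of $C_{p,n}$ and the norm of the Beurling transform are the two classical open problems named in D'Emilio's paper on martingale inequalities and Riesz vectors [DE]. See [Ba1, Ba2] for their history. The Beurling problem was recently solved [A+], and the classical lower bound turned out to be the answer. We show that for Stein's inequality the classical lower bound is not the answer.

### Previous results

*Lower bounds.* Pichorides [Pic] and Cole proved that $C_{p,1}=H_p$. Each component of $\mathbf R$ has norm $H_p$ in every dimension (Iwaniec–Martin [IM]; see also Bañuelos–Wang [BW]). Thus $C_{p,n}\ge H_p$. To my knowledge no better lower bound was known for any $p$ and $n$.

*Upper bounds.* Bañuelos and Wang [BW] proved $C_{p,n}\le2(p^*-1)$. The method of rotations, in Pisier's Gaussian form [Pis], gives
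$$C_{p,n}\le\sqrt{\pi/2}\,\|\gamma\|_{p'}H_p,$$
where $\gamma$ is a standard Gaussian variable. The ratio $C_{p,n}/H_p$ tends to $1$ as $p\to\infty$ [Ba2], but the difference between this upper bound and $H_p$ does not tend to zero.

On manifolds with nonnegative Bakry–Émery curvature, Bakry's inequality [Bak] is known with constant $2(p^*-1)$ [BO]. Boundedness for $1<p<2$ on arbitrary complete manifolds is the Coulhon–Duong conjecture, for which see the recent paper [CD].

*Weak type.* Ouyang, Spector and Stockdale [OSS] proved that the weak $(1,1)$ norm of $\mathbf R$ is at most $2$. Bañuelos, Hormozi and Volberg [BHV] proved that each component has weak $(1,1)$ norm equal to Davis's constant $K_D$ [Da], the norm of the Hilbert transform. They left the vector case open.

### New results

**Theorem A.** *Let $n\ge2$.*

1. *$C_{p,n}>H_p$ for every $p\in(1,\infty)\setminus\{2\}$.*
2. *For $1<p<2$ we have $C_{p,n}\ge\big(1+10^{-7}(2-p)\big)H_p$. In particular, $H_p$ is not asymptotically correct as $p\to1$.*
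3. *The weak type $(1,1)$ norm of $\mathbf R$ on real functions is strictly larger than $K_D$.*

For the upper bounds, let $X$ be a complete Riemannian manifold with measure $e^{-\psi}d\mathrm{vol}$, where $\psi$ is smooth. Put $\mathcal L=\Delta-\nabla\psi\cdot\nabla$ and $\Lambda=(-\mathcal L)^{1/2}$. For $p>2$ define
$$c_p=\frac{\cos^{p-1}(\pi/2p)}{\sin(\pi/2p)},\qquad \lambda_p=\left(1+\frac{(c_p-1)^2}{(p-1)^2\,c_p\,(c_p-2/p)}\right)^{1/2}.$$

**Theorem B.** *Let $\varphi\in C_c^\infty(X)$ be real valued.*

1. *If $p>2$ and $\mathrm{Ric}+\mathrm{Hess}\,\psi\ge0$, then $\|\nabla\varphi\|_p\le\lambda_pH_p\|\Lambda\varphi\|_p$.*
2. *If $1<p<2$, then $\|\nabla\varphi\|_p\le\frac1{p-1}\|\Lambda\varphi\|_p$, with no curvature assumption.*

This includes Meyer's inequality on Gauss space. In Euclidean space we obtain the following.

**Corollary C.** *For all $n\ge2$,*
$$H_p<C_{p,n}\le\lambda_pH_p\le\min\Big\{1.055\,H_p,\ H_p+\frac1{2(p-1)}\Big\}\qquad(p>2),$$
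$$H_p<C_{p,n}\le\frac1{p-1}\qquad(1<p<2).$$

For example, $1.732<C_{3,n}<1.775$ and $2.414<C_{4,n}<2.461$. We do not determine the exact value of $C_{p,n}$, and for $p>2$ we give no explicit lower bound for the gap $C_{p,n}-H_p$.

### Method

If $C_{p,n}=H_p$, the extremal function of the problem must agree in a sector with a multiple of Pichorides' harmonic function (Section 2). This forces an integral inequality, which we refute.

For $p<2$, three resonant plane waves refute it. This is in the spirit of Šverák's example [Sv]. For $p>2$ we take a second variation of one-dimensional functions in a transverse direction and test it on an analytic martingale.

For Theorem B(1) we use a Bellman function whose drift terms have no sign separately but compensate after averaging. This is the principle of [DE]. Here the compensation comes from Bochner's formula.

## 2. The extremal function

Fix $n\ge2$. For $(u,v)\in\mathbb R\times\mathbb R^2$, let $\Phi$ be one of
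$$\Phi(u,v)=|v|^p-C_{p,n}^p|u|^p\quad\text{(strong case)},\qquad \Phi(u,v)=\mathbf 1_{\{|v|>1\}}-K|u|\quad\text{(weak case)}.$$
Here $K$ is any constant for which $|\{|\mathbf Rf|>1\}|\le K\|f\|_1$ holds for real $f$ on $\mathbb R^n$. In both cases $\Phi$ is locally bounded and lower semicontinuous (lsc).

Let $\mathcal T$ be the space of real trigonometric polynomials on $\mathbb R^2$ with arbitrary nonzero frequencies $\xi\in\mathbb R^2$. The operators $\Lambda$ and $\mathbf R$ act on $\mathcal T$ by the multipliers $|\xi|$ and $i\xi/|\xi|$. Put $Tg=(g,\mathbf Rg)$.

Let $\mathsf M$ denote the mean value of an almost periodic function. A vector-valued almost periodic function $G$ has a distribution $\nu$. This is the compactly supported probability measure with $\mathsf M\Psi(G)=\int\Psi\,d\nu$ for continuous $\Psi$. We use the same formula to define $\mathsf M\Psi(G)$ for lsc $\Psi$.

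As in Burkholder's method, or in the construction of quasiconvex envelopes, define
$$B(a)=\sup_{g\in\mathcal T}\mathsf M\,\Phi(a+Tg),\qquad a\in\mathbb R^3.$$
Clearly $B\ge\Phi$, and $B$ is lsc by Fatou's lemma. Rotating $g$ and replacing $g$ by $-g$ show that $B(u,v)$ depends only on $|u|$ and $|v|$. In the strong case $B$ is homogeneous of degree $p$.

**Lemma 1.** *We have $B(0)=0$, and*
$$\mathsf M\,B(a+Tg)\le B(a)\qquad(a\in\mathbb R^3,\ g\in\mathcal T).\tag{1}$$

*Proof.* Regard $g\in\mathcal T$ as a function on $\mathbb R^n$. Let $0\le\chi\le1$ be smooth, equal to $1$ on the centered unit cube $Q$, and supported in $(1+\varepsilon)Q$. Put $f_N(x)=\chi(x/N)g(x)$.

The multiplier of $\mathbf R$ is bounded and is continuous at the frequencies of $g$. Since $\hat\chi\in L^1$, it follows that $\mathbf Rf_N-\chi(\cdot/N)\mathbf Rg\to0$ uniformly. Apply the strong or weak inequality to $f_N$, restrict its left side to $NQ$, and divide by $N^n$. Letting $N\to\infty$ and then $\varepsilon\to0$ gives $\mathsf M\Phi(Tg)\le0$. Thus $B(0)=0$.

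To prove (1), let $\nu$ be the distribution of $a+Tg$ and let $E$ be the closure of its range. Since $B$ is lsc, it suffices to show $\int b\,d\nu\le B(a)$ for every continuous $b<B$ on $E$.

By lower semicontinuity and compactness, there are $h_1,\dots,h_m\in\mathcal T$ such that the relatively open sets
$$O_j=\{w\in E:\ \mathsf M\Phi(w+Th_j)>b(w)\}$$
cover $E$. Choose disjoint compact sets $E_j\subset O_j$ with $\nu(\bigcup E_j)>1-\varepsilon$. Choose continuous functions $0\le\chi_j\le1$ with disjoint supports and $\chi_j=1$ on $E_j$. Approximate $\chi_j(a+Tg)$ uniformly by real trigonometric polynomials $P_j$, with constant terms allowed.

For large $N$, the function $g_N(x)=g(x)+\sum_jP_j(x)h_j(Nx)$ belongs to $\mathcal T$, and
$$Tg_N(x)=Tg(x)+\sum_jP_j(x)(Th_j)(Nx)+o(1)$$
uniformly. Trigonometric polynomials in $x$ and in $Nx$ become independent as $N\to\infty$, because each joint moment factors for large $N$.

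Let $N\to\infty$ and then let $P_j\to\chi_j(a+Tg)$. The distribution of $a+Tg_N$ converges weakly, with bounded supports, to that of $w+\sum_j\chi_j(w)\omega_j$. Here $w$ has law $\nu$, and $(\omega_j)$ is independent of $w$ with the law of $(Th_j)$. Since $\Phi$ is lsc,
$$B(a)\ge\mathbb E\,\Phi\Big(w+\sum_j\chi_j(w)\omega_j\Big)\ge\int b\,d\nu-O(\varepsilon).$$
The implied constant does not depend on $\varepsilon$, because the $h_j$ do not. ∎

Put $\beta(u,t)=B(u,t\mathbf e_1)$. Taking $g=r\cos x_1$ in (1) shows that $\beta$ is superharmonic on the plane.

In the strong case, use the complex coordinate
$$z=u+it\quad\text{if }p<2,\qquad z=t+iu\quad\text{if }p>2.$$
Put $\theta_0=\pi/2p$ and $S=\{z\ne0:|\arg z|<\theta_0\}$.

**Lemma 2.** *Let $p\neq2$ and $\eta=(C_{p,n}/H_p)^p-1\ge0$. There is a real number $\kappa$ such that*
$$\kappa\operatorname{Re}z^p-\eta|z|^p\le\beta(z)\le\kappa\operatorname{Re}z^p\quad(z\in S),\qquad\beta(1)=\kappa.\tag{2}$$
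*If $p>2$, then $\kappa\ge1$. If $p<2$, then $\kappa\le-\dfrac2{\pi(p-1)}$.*

*Proof.* Write $\beta(re^{i\theta})=r^ph(\theta)$. The function $h$ is even. Superharmonicity says that $\sigma=-(h''+p^2h)$ is a nonnegative measure. In particular $h$ is finite and continuous, since superharmonic functions that agree almost everywhere agree everywhere.

Put $\kappa=h(0)$. Solving the differential equation gives, for $\theta\ge0$,
$$h(\theta)=\kappa\cos p\theta-k(\theta),\qquad k(\theta)=\frac1p\int_{[0,\theta]}\sin p(\theta-\tau)\,d\sigma(\tau),$$
where an atom at $0$ is counted with half its mass. Thus $k\ge0$ on $[0,\pi/p]$, and $k$ is nondecreasing on $[0,\theta_0]$.

At $z=e^{i\theta_0}$ we have $|t|=H_p|u|$, so $\Phi=-\eta|t|^p\ge-\eta$ there. Hence $k(\theta_0)=-h(\theta_0)\le\eta$, which proves (2).

If $p>2$, then $\kappa\ge\Phi(0,\mathbf e_1)=1$. If $p<2$, then
$$1\le h(\pi/2)\le\kappa\cos(p\pi/2)=-\kappa\sin\frac{(p-1)\pi}2,$$
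which gives the stated bound. ∎

## 3. Lower bounds for $p<2$ and for weak type

Let $\xi_1,\xi_2,\xi_3$ be unit vectors in $\mathbb R^2$ with sum zero, so that $\xi_i\cdot\xi_j=-\frac12$ for $i\ne j$. Put $\alpha_j=\xi_j\cdot x$ and
$$g=-\sum_j\cos\alpha_j,\qquad \mathbf Rg=\sum_j\xi_j\sin\alpha_j,\qquad W=g+i|\mathbf Rg|.$$
Since $\alpha_1+\alpha_2+\alpha_3=0$,
$$\mathsf M(\cos\alpha_1\cos\alpha_2\cos\alpha_3)=\tfrac14,\qquad \mathsf M(\cos\alpha_1\sin\alpha_2\sin\alpha_3)=-\tfrac14.$$
Only products with three distinct indices contribute to cubic means. Therefore $\mathsf Mg^3=-\frac32$ and $\mathsf M(g|\mathbf Rg|^2)=-\frac34$. Also $\mathsf Mg^2=\mathsf M|\mathbf Rg|^2=\frac32$, and $Tg$ is a sum of three unit vectors. Hence
$$|W|\le3,\quad\mathsf M|W|^2=3,\quad\mathsf M\operatorname{Re}W=\mathsf M\operatorname{Re}W^2=0,\quad\mathsf M\operatorname{Re}W^3=\tfrac34.\tag{3}$$
For a function of one variable the last mean would vanish.

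**Proof of Theorem A(2).** Put $\mu=-\binom p3=p(p-1)(2-p)/6>0$ and $\varepsilon=1/30$. For $j\ge4$ we have $|\binom pj|\le\mu/2$ and $\mathsf M|W|^j\le3^{j-1}$. By (3), the function $z=1+\varepsilon W$ satisfies
$$\mathsf M\operatorname{Re}z^p\le1-\frac34\mu\varepsilon^3+\frac\mu2\cdot\frac{27\varepsilon^4}{1-3\varepsilon}=1-\frac{\mu\varepsilon^3}4.$$
Since $|z-1|\le0.1$, the values of $z$ lie in $S$ and $|z|^p\le1.21$. Apply (1) at $a=(1,0)$ to $\varepsilon g$, and use (2) with $\kappa<0$:
$$\kappa\ge\mathsf M\beta(z)\ge\kappa\Big(1-\frac{\mu\varepsilon^3}4\Big)-1.21\,\eta.$$
It follows that
$$\eta\ge\frac{|\kappa|\mu\varepsilon^3}{4\cdot1.21}\ge\frac{p(2-p)}{1.21\cdot12\pi\cdot27000}\ge8\cdot10^{-7}p(2-p).$$
Write $C_{p,n}/H_p=1+x$. If $x\le1$, then $\eta=(1+x)^p-1\le2px$, and the claim follows. If $x>1$ there is nothing to prove. ∎

**Proof of Theorem A(3).** Suppose that the weak inequality holds with $K=K_D$. Let $D(u,t)$ be the Poisson extension of $|u|$ to the strip $|t|<1$. It is even in $t$ and satisfies
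$$D(0,0)=1/K_D,\qquad |u|\le D(u,t)\le|u|+1/K_D;$$
see [Da] or [BHV, §2.1].

For $\ell>1$, the function $\beta-1+K\ell D(u/\ell,t/\ell)$ is superharmonic and bounded below in the strip $|t|<\ell$. It has nonnegative lower limits on the two boundary lines, because $\beta\ge\Phi$. By the minimum principle it is nonnegative.

Letting $\ell\downarrow1$ gives $\beta\ge1-KD$ for $|t|<1$. Both sides vanish at the origin. By the strong minimum principle, $\beta=1-KD$ in this strip.

Write $D=\operatorname{Re}\Psi(u+it)$, with $\Psi$ holomorphic in the strip and real on the real axis. For real $u$ and small $\varepsilon$ of either sign, (1) and (3) give
$$0\le\mathsf M\operatorname{Re}\Psi(u+\varepsilon W)-\Psi(u)=\tfrac18\Psi'''(u)\varepsilon^3+O(\varepsilon^4).$$
Thus $\Psi'''\equiv0$. No polynomial satisfies $|u|\le\Psi(u)\le|u|+1/K_D$ on $\mathbb R$, so this is a contradiction. ∎

## 4. The lower bound for $p>2$

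Let $p>2$ and suppose that $C_{p,n}=H_p$. By Lemma 2, $\beta=\kappa\operatorname{Re}z^p$ in $S$, with $\kappa>0$. Apply (1) with $a=(0,\mathbf e_1)$ and $g=\Lambda U$. We obtain
$$\mathsf M\operatorname{Re}\big(|\mathbf e_1+\nabla U|+i\Lambda U\big)^p\le1\tag{4}$$
for every $U\in\mathcal T$ such that the expression in parentheses ranges in a compact subset of $S$. We show in three steps that (4) is false.

### Step 1. A transverse second variation

Let $F(x)=1+\sum_{j\ge1}a_je^{ijx}$ be a trigonometric polynomial with values in $S$. Since $S$ is convex, the holomorphic extension of $F$ maps the closed unit disc into $S$. Every real power of $F$ therefore has mean $1$ and only nonnegative frequencies.

The real function $U_0=\operatorname{Re}\sum_j a_je^{ijx}/(ij)$ satisfies $1+U_0'+i\Lambda U_0=F$. So $U_0(x_1)$ gives equality in (4).

Let $\phi=\phi_++\phi_-$ be a real $2\pi$-periodic trigonometric polynomial of mean zero, split into positive and negative frequencies. For $k>0$ put
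$$U(x_1,x_2)=U_0(x_1)+\varepsilon\phi(x_1)\tau(x_2),\qquad\tau(x_2)=\sqrt2\cos kx_2.$$
With $G_k=\phi'+i(k^2-\partial_x^2)^{1/2}\phi$, we have
$$|\mathbf e_1+\nabla U|+i\Lambda U=F+\varepsilon\tau G_k+\varepsilon^2\frac{\phi^2(\tau')^2}{2\operatorname{Re}F}+O(\varepsilon^3).$$
Insert this in (4). The term of order $\varepsilon$ vanishes on averaging in $x_2$. Since $\mathsf M\tau^2=1$ and $\mathsf M(\tau')^2=k^2$, the term of order $\varepsilon^2$ gives
$$k^2\,\mathsf M\Big[\frac{\operatorname{Re}F^{p-1}}{\operatorname{Re}F}\phi^2\Big]+(p-1)\operatorname{Re}\mathsf M\big[F^{p-2}G_k^2\big]\le0.\tag{5}$$

The map $\phi\mapsto G_k$ has multiplier $i(j+\sqrt{j^2+k^2})$. As $k\to0$,
$$G_k=i\Big(2\Lambda\phi_++\frac{k^2}2\Lambda^{-1}\phi\Big)+O(k^4).$$
A function with only positive frequencies has mean zero, so
$$\mathsf M[F^{p-2}G_k^2]=-2k^2\,\mathsf M\big[F^{p-2}\,\Lambda\phi_+\,\Lambda^{-1}\phi_-\big]+O(k^4).$$
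Divide (5) by $k^2$ and let $k\to0$. Using $\operatorname{Re}F^{p-1}>0$ and $\phi^2/\operatorname{Re}F\ge2\phi-\operatorname{Re}F$, we get
$$\mathsf M\big[(2\phi-\operatorname{Re}F)\operatorname{Re}F^{p-1}\big]\le2(p-1)\operatorname{Re}\mathsf M\big[F^{p-2}\,\Lambda\phi_+\,\Lambda^{-1}\phi_-\big].\tag{6}$$

### Step 2. Analytic martingales

We now separate frequencies, as in Bourgain [Bo]. Let $\zeta_1,\zeta_2,\dots$ be independent and uniform on the unit circle. Let $d_j$ and $b_j$ be complex trigonometric polynomials in $\zeta_1,\dots,\zeta_{j-1}$. Put
$$Z_0=1,\qquad Z_j=Z_{j-1}+d_j\zeta_j,\qquad\phi=\sum_{j=1}^m\operatorname{Re}(b_j\zeta_j),\qquad A_j=Z_{j-1}^{p-2}.$$
Assume that $Z_1,\dots,Z_m$ take all their values in $S$. By the mean value property, every holomorphic function on $S$ maps $(Z_j)$ to a martingale.

Substitute $\zeta_j=e^{iN^jx}$, with $N$ a large integer. The frequencies of $d_j\zeta_j$ and $b_j\zeta_j$ are $N^j+O(N^{j-1})$. So (6) applies with $F=Z_m$ and $\phi_+=\frac12\sum_j b_j\zeta_j$. Moreover,
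$$\Lambda^{\pm1}(b_j\zeta_j)=N^{\pm j}\big(b_j\zeta_j+O(1/N)\big).$$
As $N\to\infty$, means of continuous functions of $(\zeta_1,\dots,\zeta_m)$ converge to expectations.

The right side of (6) equals
$$\frac{p-1}2\sum_{j,l}\operatorname{Re}\mathsf M\big[F^{p-2}\,\Lambda(b_j\zeta_j)\,\Lambda^{-1}(\overline{b_l\zeta_l})\big].$$
The terms with $j>l$ vanish, since all their frequencies are positive. The terms with $j<l$ are $O(1/N)$. The limit is therefore
$$\frac{p-1}2\sum_j\operatorname{Re}\mathbb E\big[Z_m^{p-2}|b_j|^2\big]=\frac{p-1}2\sum_j\mathbb E\big[|b_j|^2\operatorname{Re}A_j\big].$$

For the left side of (6), write
$$2\phi-\operatorname{Re}Z_m=-1+\sum_j\operatorname{Re}\big((2b_j-d_j)\zeta_j\big).$$
The coefficient of $\zeta_j$ in the power series of $Z_j^{p-1}$ is $(p-1)A_jd_j$. By the martingale property, the left side converges to
$$-1+\frac{p-1}2\sum_j\mathbb E\operatorname{Re}\big[A_jd_j\overline{(2b_j-d_j)}\big].$$
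We conclude that
$$\sum_{j=1}^m\mathbb E\Big[2\operatorname{Re}(A_jd_j\overline{b_j})-(|d_j|^2+|b_j|^2)\operatorname{Re}A_j\Big]\le\frac2{p-1}.$$

By uniform approximation, this remains true for continuous $d_j$ and $b_j$, as long as the $Z_j$ take values in $S$. Since $\operatorname{Re}A_j>0$, we may choose $b_j=A_jd_j/\operatorname{Re}A_j$. This gives
$$\sum_{j=1}^m\mathbb E\Big[\frac{(\operatorname{Im}A_j)^2}{\operatorname{Re}A_j}\,|d_j|^2\Big]\le\frac2{p-1}.\tag{7}$$

### Step 3. A martingale that violates (7)

Let $r(z)=\frac12\operatorname{dist}(z,\partial S)$, and take $d_j=r(Z_{j-1})$ for all $j\ge1$. Below, $c$ and $C$ denote positive constants depending only on $p$. For $z\in S$,
$$J(z):=\frac{(\operatorname{Im}z^{p-2})^2}{\operatorname{Re}z^{p-2}}\,r(z)^2\ge c\,|z|^{p-4}(\operatorname{Im}z)^2\,r(z)^2.$$
This is the point where $p\ne2$ is used. By (7), $\sum_j\mathbb EJ(Z_j)<\infty$.

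Let $z'=z+r(z)\zeta$, with $\zeta$ uniform on the circle. Then $|z|/2\le|z'|\le3|z|/2$ and $r(z')\ge r(z)/2$. Also
$$\mathbb E(\operatorname{Im}z')^2=(\operatorname{Im}z)^2+\tfrac12r(z)^2\ge c|z|^2,$$
because the middle expression is continuous, homogeneous of degree two, and positive on $\overline S\setminus\{0\}$. Hence $\mathbb EJ(z')\ge c|z|^{p-2}r(z)^2$. Taylor's formula now gives
$$\mathbb E|z'|^p-|z|^p\le C|z|^{p-2}r(z)^2\le C\,\mathbb EJ(z').$$

Summing along the martingale, we find $\sup_j\mathbb E|Z_j|^p<\infty$. So $Z_j$ converges almost surely and in $L^p$ to a limit $Z_\infty$. Since $r(Z_j)=|Z_{j+1}-Z_j|\to0$, this limit lies on $\partial S$, where $\operatorname{Re}z^p=0$. But then
$$0=\mathbb E\operatorname{Re}Z_\infty^p=\lim_j\mathbb E\operatorname{Re}Z_j^p=1.$$
This contradiction completes the proof of Theorem A. ∎

## 5. The upper bound for $p>2$

### 5.1 The Bellman function

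For $s\ge0$ and $t\in\mathbb R$, write $s+it=re^{i\theta}$. Pichorides' function is
$$V^0(t,s)=\begin{cases}c_p\,r^p\cos p\theta,&|\theta|\le\pi/2p,\\ s^p-H_p^p|t|^p,&|\theta|\ge\pi/2p.\end{cases}$$
At $\theta=\pi/2p$ both expressions vanish and have $\theta$-derivative $-pc_pr^p$. So $V^0$ is $C^1$, with locally bounded second derivatives. In both regions,
$$sV^0_{ss}\ge(p-1)V^0_s,\qquad V^0_{tt}\le-V^0_{ss}.\tag{8}$$
In the inner region, the first inequality reads $\cos\theta\cos(p-2)\theta\ge\cos(p-1)\theta$, and the second is an equality. In the outer region, the first is an equality, and the second follows from $s\le H_p|t|$ and $H_p\ge1$.

By (8), the ratio $q=V^0_s/(ps^{p-1})$ is nondecreasing in $s$. It equals $1$ in the outer region and tends to $c_p$ as $s\to\infty$. Thus $1\le q\le c_p$. Integrating in $s$ gives $V^0\ge s^p-H_p^p|t|^p$.

For a function $V(u,s)$ define
$$\rho=\frac{V_s}s,\qquad L=-(V_{uu}+V_{ss}),\qquad P=V_{ss}-2(p-1)s^{p-2},\qquad\delta=\rho-ps^{p-2}.$$

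**Lemma 3.** *For each $\varepsilon>0$ there is a function $V(u,s)$, homogeneous of degree $p$ and smooth for $s>0$, with the following properties. It has the form $s^p-C|u|^p$ in a conical neighbourhood of $\{s=0,\ u\neq0\}$. It satisfies $V\ge s^p-(\lambda_p+\varepsilon)^pH_p^p|u|^p$. Finally,*
$$2s^{p-2}\le\rho\le V_{ss},\qquad\begin{pmatrix}L&\delta\\ \delta&P\end{pmatrix}\ge0.\tag{9}$$

*Proof.* First take $V(u,s)=V^0(\ell u,s)$ with $\ell\ge\lambda_p$. Then $\rho=pqs^{p-2}$, and the first part of (9) follows from (8). Also by (8),
$$L\ge(\ell^2-1)p(p-1)q\,s^{p-2},\qquad P\ge p(p-1)\Big(q-\frac2p\Big)s^{p-2},\qquad\delta=p(q-1)s^{p-2}.$$
So the matrix is nonnegative provided
$$\ell^2-1\ge\frac1{(p-1)^2}\cdot\frac{q-1}q\cdot\frac{q-1}{q-2/p}.$$
The right side increases with $q\ge1$ and equals $\lambda_p^2-1$ at $q=c_p$. Thus (9) holds almost everywhere.

Now average $V^0(\ell u,s)$ over $\ell$, against a smooth probability density supported in $(\lambda_p,\lambda_p+\varepsilon)$. The conditions (9) are convex in $V$, so they persist. For $s>0$ and $u\ne0$ the average is smooth, because it is a multiplicative mollification in $u/s$. Near a point with $u=0$ and $s>0$, the integrand is already smooth. The remaining properties follow from those of $V^0$. ∎

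Since $p>2$, the function $(u,v)\mapsto V(u,|v|)$ is $C^2$. Put
$$\omega=\rho-2s^{p-2}\ge0,\qquad w=\rho+\omega.$$
Direct differentiation gives
$$\begin{gathered}s\omega_u=V_{us},\qquad\omega+s\omega_s=P,\\ sw_u=2V_{us},\qquad sw_s=2(P-\delta),\qquad w=V_{ss}-P+2\delta.\end{gathered}\tag{10}$$
The maps $(u,v)\mapsto\omega(u,|v|)v$ and $(u,v)\mapsto w(u,|v|)v$ are $C^1$, with zero derivative at $v=0$.

### 5.2 Concavity along the Poisson flow

All integrals and divergences refer to the weighted measure on $X$. For $y\ge0$ put
$$U=e^{-y\Lambda}\varphi,\qquad u=U_y,\qquad v=\nabla U,\qquad s=|v|,\qquad e=v/s,$$
$$a=u_y=-\operatorname{div}v,\qquad b=\nabla u=v_y,\qquad Q=\operatorname{Hess}U,\qquad m=e\cdot Qe.$$
Where $v=0$, let $e$ be any unit vector; the coefficients of all terms involving $e$ vanish there. We have $u_{yy}=-\mathcal Lu$ and $v_{yy}=\nabla a$. Where $s>0$ we have $\nabla s=Qe$.

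Bochner's formula and the curvature assumption give
$$\operatorname{div}(Qv)=\Gamma_2-v\cdot\nabla a,\qquad\Gamma_2:=|Q|^2+(\mathrm{Ric}+\mathrm{Hess}\,\psi)(v,v)\ge|Qe|^2.\tag{11}$$

We use the following standard facts; see [Bak] and [BGL, Chapter 3].

- The formula $\Lambda\varphi=\frac1{2\sqrt\pi}\int_0^\infty(\varphi-e^{t\mathcal L}\varphi)t^{-3/2}dt$ gives $\Lambda\varphi\in L^1\cap L^\infty$. So $u$ is bounded.
- The estimate $|\nabla e^{t\mathcal L}\varphi|\le e^{t\mathcal L}|\nabla\varphi|$ and subordination show that $v$ is bounded.
- The function $U$ is smooth. By the spectral theorem, all its $y$-derivatives and their gradients are continuous in $y\ge0$ with values in $L^2$. Moreover $\|u\|_2=\|v\|_2\to0$ as $y\to\infty$.
- Since $C_c^\infty$ is a core for $\mathcal L$, the integrated Bochner formula gives $\int\Gamma_2\le\|\mathcal LU\|_2^2<\infty$.

Consequently the vector fields $V_u b$, $wav$ and $\omega Qv$ are $C^1$ and integrable, with integrable divergence. On a complete manifold such divergences integrate to zero. These facts justify the differentiations and integrations by parts below.

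Let $I(y)=\int_XV(u,s)$. Differentiating twice and using $\rho\le V_{ss}$, we get
$$I''\le\int\Big[V_{uu}a^2+2V_{us}\,a\,(b\cdot e)+V_{ss}|b|^2+V_uu_{yy}+\rho\,v\cdot\nabla a\Big].\tag{12}$$
Integration by parts gives
$$\int V_uu_{yy}=\int\big[V_{uu}|b|^2+V_{us}\,b\cdot Qe\big].\tag{13}$$

The key step is to write $\rho=w-\omega$ in the last term of (12) and to treat the two parts differently. In the first part we move the derivative off $a$. By (10),
$$\int w\,v\cdot\nabla a=-\int a\operatorname{div}(wv)=\int\big[wa^2-2V_{us}\,a\,(b\cdot e)-2(P-\delta)am\big].\tag{14}$$
In the second part we use (11), together with (10) and $\omega,P\ge0$:
$$\begin{aligned}\int\omega\,v\cdot\nabla a&=\int\big[\omega\Gamma_2+\nabla\omega\cdot Qv\big]\\ &\ge\int\big[(\omega+s\omega_s)|Qe|^2+s\omega_u\,b\cdot Qe\big]\ge\int\big[Pm^2+V_{us}\,b\cdot Qe\big].\end{aligned}\tag{15}$$

Insert (13)–(15) in (12). All terms containing $V_{us}$ cancel. Using $w=V_{ss}-P+2\delta$ and then (9), we obtain
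$$I''\le-\int\Big[L|b|^2+La^2-2\delta\,a(a+m)+P(a+m)^2\Big]\le0.$$

Thus $I$ is concave on $[0,\infty)$. Since $u$ and $v$ are bounded, $|I(y)|\le C(\|u\|_2^2+\|v\|_2^2)\to0$ as $y\to\infty$. A concave function with a finite limit at infinity is nondecreasing, so $I(0)\le0$.

At $y=0$ we have $u=-\Lambda\varphi$ and $v=\nabla\varphi$. Lemma 3 gives
$$\|\nabla\varphi\|_p^p-(\lambda_p+\varepsilon)^pH_p^p\|\Lambda\varphi\|_p^p\le I(0)\le0.$$
Letting $\varepsilon\to0$ proves Theorem B(1). ∎

## 6. The upper bound for $p<2$

We combine the obstacle decomposition of [OSS] with the Burkholder–Šverák integrand. That integrand is used with a different projection in [A+]. Fix $\varepsilon>0$.

**Lemma 4.** *Every real $f\in L^2(X)$ can be written as $f=g+(\varepsilon+\Lambda)h$, where $g\in L^2$, $h\in D(\Lambda)=W^{1,2}(X)$, and*
$$|g|\le1,\qquad|g|=1\text{ a.e. on }\{h\ne0\},\qquad\|g\|_2^2\le\langle f,g\rangle.$$

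*Proof.* For $\tau>0$ let $\sigma_\tau(t)=\max(-1,\min(1,t/\tau))$. The map
$$h\mapsto(\varepsilon+\tau^{-1}+\Lambda)^{-1}\big(f+h/\tau-\sigma_\tau(h)\big)$$
is a strict contraction of $L^2$. Its fixed point $h_\tau$ satisfies $f=g_\tau+(\varepsilon+\Lambda)h_\tau$, with $g_\tau=\sigma_\tau(h_\tau)$.

Let $j$ be the convex primitive of $\sigma_\tau$ with $j(0)=0$. Since $e^{-y\Lambda}$ is symmetric and sub-Markovian, Jensen's inequality gives $\int j(e^{-y\Lambda}h_\tau)\le\int j(h_\tau)$. Differentiating at $y=0$ gives $\langle g_\tau,\Lambda h_\tau\rangle\ge0$. Also $g_\tau h_\tau\ge0$. Hence $\|g_\tau\|_2^2\le\langle f,g_\tau\rangle$, and so $\|g_\tau\|_2\le\|f\|_2$.

Pointwise, $g_\tau$ is a subgradient of $|\cdot|$ at $h_\tau-\tau g_\tau$. Subtracting the equations for $\tau$ and $\tau'$ and using monotonicity of subgradients, we get
$$\begin{aligned}\varepsilon\|h_\tau-h_{\tau'}\|_2^2&\le-\langle g_\tau-g_{\tau'},h_\tau-h_{\tau'}\rangle\\ &\le-\langle g_\tau-g_{\tau'},\tau g_\tau-\tau'g_{\tau'}\rangle\le2(\tau+\tau')\|f\|_2^2.\end{aligned}$$
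So along a sequence $\tau\to0$ we have $h_\tau\to h$ in $L^2$ and almost everywhere, and $g_\tau\to g$ weakly. Then $h=(\varepsilon+\Lambda)^{-1}(f-g)$. On $\{h\ne0\}$ we have $g_\tau\to\operatorname{sgn}h$ almost everywhere. The two inequalities pass to the weak limit. ∎

**Proof of Theorem B(2).** The operator $R_\varepsilon=\nabla(\varepsilon+\Lambda)^{-1}$ is a contraction on $L^2$. For $u\in\mathbb R$ and $s\ge0$ put
$$E(u,s)=\begin{cases}s^2-u^2,&|u|+s\le1,\\ 1-2|u|,&|u|+s>1.\end{cases}$$
When $|u|\le1$, this is the minimum of the two expressions. It follows that, for all $u$ and $s$,
$$E(u,s)\le1-2|u|,\qquad E(u,s)\le s^2+t^2-2ut\quad\text{whenever }|t|\le1.$$

Decompose $f$ as in Lemma 4, so that $R_\varepsilon f=R_\varepsilon g+\nabla h$. On $\{h\ne0\}$ use the first bound and $|g|=1$. On $\{h=0\}$ we have $\nabla h=0$ almost everywhere, and we use the second bound with $t=g$. In both cases
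$$E(f,|R_\varepsilon f|)\le|R_\varepsilon g|^2+g^2-2fg.$$
Therefore
$$\int E(f,|R_\varepsilon f|)\le2\|g\|_2^2-2\langle f,g\rangle\le0.\tag{16}$$

For $1<p<2$, direct integration gives the identity (see [BM])
$$\int_0^\infty t^{p-1}E(u/t,s/t)\,dt=\frac2{p(2-p)}\Big(s-\frac{|u|}{p-1}\Big)(s+|u|)^{p-1}.$$
Burkholder's pointwise inequality [Bu] states that
$$s^p-\frac{|u|^p}{(p-1)^p}\le p^{2-p}\Big(s-\frac{|u|}{p-1}\Big)(s+|u|)^{p-1}.$$

Let $f\in L^2\cap L^p$. Apply (16) to $f/t$ and integrate against $t^{p-1}dt$. The negative part of $E(u,s)$ is at most $\min(u^2,2|u|)$, so its double integral is at most $C\|f\|_p^p$. We may therefore exchange the integrals, and we obtain
$$\|R_\varepsilon f\|_p\le\frac1{p-1}\|f\|_p.$$
Take $f=(\varepsilon+\Lambda)\varphi$ and let $\varepsilon\to0$. ∎

## 7. Proof of Corollary C

The lower bounds are Theorem A. Since $\Lambda C_c^\infty(\mathbb R^n)$ is dense in $L^p(\mathbb R^n)$, Theorem B gives $C_{p,n}\le1/(p-1)$ for $p<2$ and $C_{p,n}\le\lambda_pH_p$ for $p>2$.

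It remains to estimate $\lambda_p$. With $\theta_0=\pi/2p$, concavity of the sine gives
$$1\le c_p\le H_p=\frac{\sin(p-1)\theta_0}{\sin\theta_0}\le p-1.$$
The formula for $\lambda_p$ is increasing in $c_p$. Putting $x=p-1$, we get
$$\lambda_p^2-1\le\frac{x^2-1}{x^3(x+2)}\le\min\Big\{\frac19,\frac1{x^2}\Big\}.$$
For the bound $\frac19$, note that $x^4+2x^3-9x^2+9$ attains its minimum on $[1,\infty)$ at $x=\frac32$, where it equals $\frac9{16}$.

Hence $\lambda_p\le\sqrt{10}/3<1.055$, and $(\lambda_p-1)H_p\le H_p/(2x^2)\le1/(2x)$. ∎
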